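\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Prym varieties of an arbitrary curve]{Isogenies and Hodge groups of the $p$-power Prym varieties of an arbitrary curve}
\author{Claude}
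\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Prym varieties of the cyclic \'etale covers of $p$-power degree of fixed complex curves of genus at least three, with no genericity assumption on the curves. We prove a Torelli theorem up to isogeny: for two given curves, and outside finitely many proper torsion cosets of characters, two such Prym varieties share an isogeny factor only if the curves and the covers are isomorphic. We also determine their Hodge groups and deduce the Hodge, Tate and Mumford--Tate conjectures for them.
\end{abstract}

\maketitle

\section{Introduction}

Prym varieties of cyclic covers have long served as a testing ground for the conjectures on algebraic cycles, notably since C.~Schoen \cite{Schoen} proved that their Weil classes are algebraic. Their Hodge theory is well understood when the base curve is very general. The monodromy computations of E.~Looijenga \cite{Looijenga}, extended to non-abelian covers by A.~Landesman, D.~Litt and W.~Sawin \cite{LLS}, show that the Hodge group is then as large as the deck group allows. The Hodge conjecture is known for such generic members \cite{BP,OpenAI}, and there are generic Torelli theorems for polarized Prym varieties (see e.g., \cite{BS}).

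All of these arguments move the curve in moduli. In this paper we fix the curve and vary the cover. We ask whether most Prym varieties of a \emph{given} curve behave like those of a very general one, and when two of them can be isogenous. The curve may be hyperelliptic, have many automorphisms, or have a Jacobian with complex multiplication. The published results for individual curves that we know of, such as those of Yu.~Zarhin \cite{Zarhin} on branched covers of the line, need a largeness hypothesis on a Galois group.

Let $C$ be a smooth projective complex curve of genus $g$ with Jacobian $J$, and let $p$ be a prime. Put $H=H_1(C,\IZ_p)$ and $X(C)=\Hom(H,\mu_{p^\infty})$. A character $\chi\in X(C)$ of order $p^n>1$ defines a cyclic \'etale cover $C_\chi\to C$. Its Prym variety $P_\chi$ is the part of $\Jac(C_\chi)$ on which the deck group acts through faithful characters. It has dimension $(g-1)\varphi(p^n)$ and an action, up to isogeny, of $\IQ(\chi)=\IQ(\mu_{p^n})$. We write $\IQ(\chi)^+$ for the real subfield. We call a subset of $X(C)$ \emph{thin} if there are finitely many non-zero $h_1,\dots,h_s\in H$ such that each of its members is trivial on some $h_i$. A thin set contains only $O(p^{(2g-1)n})$ of the $p^{2gn}$ characters of order dividing $p^n$. We prove the following.

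\begin{theorem}\label{thm:torelli}
Let $C$ and $C'$ be smooth projective complex curves of genus at least three, possibly equal. There are thin sets $Z\subset X(C)$ and $Z'\subset X(C')$ such that for $\chi\notin Z$ and $\chi'\notin Z'$ the following are equivalent:
\begin{enumerate}
\item $P_\chi$ and $P_{\chi'}$ have a non-zero isogeny factor in common;
\item there is an isomorphism $f:C\to C'$ such that $f^*\chi'$ and $\chi$ generate the same group.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:hodge}
Let $C$ be a smooth projective complex curve of genus $g\geq3$. There is a thin set $Z\subset X(C)$ with the following properties.
\begin{enumerate}
\item If $C$ is not hyperelliptic and $\chi\notin Z$, then $P_\chi$ is simple with endomorphism algebra $\IQ(\chi)$. Its Hodge group is the restriction of scalars from $\IQ(\chi)^+$ of a special unitary group in $2g-2$ variables.
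\item If $C$ is hyperelliptic and $\chi\notin Z$, then $P_\chi$ is isogenous to $B^2$, where $B$ is simple with endomorphism algebra $\IQ(\chi)^+$ and Hodge group $\Res_{\IQ(\chi)^+/\IQ}\mathrm{Sp}_{2g-2}$.
\item Every finite product of varieties $P_\chi$ with $\chi\notin Z$, repetitions allowed, satisfies the Hodge conjecture. It satisfies the Mumford--Tate and Tate conjectures over any finitely generated field of definition.
\end{enumerate}
\end{theorem}

In both theorems $Z$ can be taken \emph{finite} when $\End(J)\otimes\IQ_p$ is a division algebra. In general it cannot, see Remark \ref{rem:examples}. We also obtain a counterpart in characteristic zero of the problem, studied over finite fields by A.~Sutherland and J.~F.~Voloch \cite{SV}, of recognizing a curve from the isogeny classes of its abelian covers.

\begin{cor}\label{cor:tower}
Let $C$ and $C'$ be non-isomorphic curves of genera $g\geq g'\geq3$, and let $C_n$ and $C'_n$ be their maximal abelian \'etale covers of exponent $p^n$. A common isogeny factor of $\Jac(C_n)$ and $\Jac(C'_n)$ has dimension $O(p^{(2g-1)n})$. In particular these Jacobians are not isogenous for large $n$.
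\end{cor}

The Tate modules of the $P_\chi$ are specializations of one Galois module over $\IZ_p[[H]]$, a point of view due to Y.~Ihara \cite{Ihara}. At a character of infinite order, $p$-adic Hodge theory splits the fibre of this module into lines indexed by the zeros of a differential on $C$. This is the $p$-adic form of a phenomenon from generic vanishing theory \cite{GL}, and we establish it in Section \ref{sec:setup}. Our main point, proved in Section \ref{sec:criterion}, is that Galois-stable subspaces must respect a grading of these lines by the $p$-adic logarithms of the zeros. The resulting torus is analogous to the one that T.~Kr\"amer \cite{Kraemer} attaches to the Gauss map in convolution Tannaka groups. The idea of recovering a curve from Hodge--Tate differentials goes back to S.~Mochizuki \cite{Mochizuki}. In Section \ref{sec:special} we return to characters of finite order by the formal Manin--Mumford theorem, which replaces an infinite set of coincidences by a formal subtorus that can be classified. The same reduction is used for $p$-adic families of automorphic forms in \cite{SerbanBianchi}.

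Our method does not make the sets $Z$ effective, and it does not treat genus two or characters of arbitrary order. It would be interesting to remove these restrictions.

\section{Setup}\label{sec:setup}

We fix curves $C$ and $C'$ of genus at least three, taking $C'=C$ when only one curve is involved. A prime marks the objects attached to $C'$. We put $r=2g-2$. The curves are defined over a finitely generated field $K\subset\IC$, which we freely replace by finite extensions. We choose rational base points $o$ and $o'$, which are Weierstrass points in the hyperelliptic case. The group $G_K$ acts on $\pi=\pi_1(C_{\overline K},o)$ and on its quotient $H=T_pJ$. Let
\[
\Gamma=\ker\bigl(G_K\to\mathrm{GL}(H\oplus H')\bigr).
\]
By the Weil pairing, the cyclotomic character $\varepsilon$ is trivial on $\Gamma$.

We fix an embedding $\overline K\hookrightarrow\overline{\IQ}_p\subset\IC_p$. Let $\cO$ be the ring of integers of a finite extension of $\IQ_p$, and let $K_v$ be a finite extension of $\IQ_p$ containing $K$ and $\cO$. Put $\Lambda=\cO[[H]]$ and let $F$ be its fraction field. Elements of $\Lambda$ are analytic functions on the rigid group $\cX$ of continuous characters $H\to1+\mathfrak m_{\IC_p}$, whose torsion subgroup is $X=X(C)$. A \emph{torsion coset} is a translate in $X$ of the annihilator of a saturated submodule of $H$. We use the formal Manin--Mumford theorem in the following form, valid for any free $\IZ_p$-module $H$ of finite rank.

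\begin{theorem}[\cite{Monsky}, see also \cite{Serban}]\label{thm:MM}
The zeros in $X$ of an ideal of $\Lambda$ form a finite union of torsion cosets.
\end{theorem}

In particular a non-zero element of $\Lambda$ has a thin set of zeros in $X$. We say that a property holds for \emph{almost all} $\chi\in X$ if it holds outside a thin set. Let $L_\chi$ be the torsion line bundle attached to $\chi\in X$.

\begin{lemma}\label{lem:embed}
For almost all $\chi$, the bundle $L_\chi\otimes\Omega$ is free of base points and so defines a morphism $\Phi_\chi:C\to\IP^{g-2}$. Outside any given thin set there are finitely many such $\chi$ for which the product of the $\Phi_\chi$ is a closed embedding.
\end{lemma}

\begin{proof}
Let $L$ be non-trivial of degree zero. An effective divisor $D$ imposes $\deg D$ conditions on $H^0(L\otimes\Omega)$ unless $L^{-1}(D)$ has a section. The $L$ with a base point thus lie on the surface $C-C\subset J$, and the $L$ that fail to separate a given $D$ of degree two also lie on a surface. As $g\geq3$, Raynaud's theorem \cite{Raynaud} shows that the corresponding sets of characters are thin. The last claim follows since $\mathrm{Sym}^2C$ is Noetherian.
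\end{proof}

\subsection{The universal module}
Let $M=H^1(\pi,\Lambda)$, for the tautological character $\pi\to\Lambda^\times$. The standard presentation of $\pi$ computes $M$ by a complex $\Lambda\to\Lambda^{2g}\to\Lambda$, in which the entries of each map generate the augmentation ideal. Away from the trivial character, $M$ is therefore a vector bundle of rank $r$ with fibres $M_\chi=H^1(\pi,\IC_p(\chi))$. The group $G_K$ acts semilinearly on $M$, and $\Gamma$ acts linearly. For $\chi\in X$ of order $p^n>1$ there is a $\Gamma$-equivariant decomposition
\begin{equation}\label{eq:decomp}
H^1(P_\chi,\IC_p)=\bigoplus_{a\in(\IZ/p^n)^\times}M_{\chi^a}.
\end{equation}
The cup product is a $\Gamma$-invariant duality between $M_\chi$ and $M_{\chi^{-1}}$. If $C$ is hyperelliptic with involution $\iota$, then $m\cup\iota^*m'$ is a $\Gamma$-invariant symplectic form on the bundle $M$. We write $\mathbf P(M)$ for $\mathrm{PSp}(M)$ in that case and for $\mathrm{PGL}(M)$ otherwise. For $\sigma\in\Gamma$ put
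\[
t_\sigma(\chi)=\tr(\sigma\mid\End M_\chi).
\]
This function is regular away from the augmentation ideal, which has height at least two, so $t_\sigma\in\Lambda$.

A \emph{twist} of $M$ is given by one of our two curves, say $C'$, a $G_K$-equivariant isomorphism $\alpha:H'\to H$, and a $G_K$-invariant character $\eta\in X'$ with values in $\cO$. We then put
\[
\chi^\sharp=\eta\cdot(\chi\circ\alpha)
\]
and let $M^\sharp$ be the pullback of $M'$ under $\chi\mapsto\chi^\sharp$. It is again a semilinear $G_K$-module over $\Lambda$.

\subsection{Evaluation at the zeros of a differential}
Fix a generator of $\IZ_p(1)$. The Hodge--Tate sequence \cite{Tate,Scholze} reads
\[
0\to H^1(C_{\IC_p},\cO_C)\to\Hom(H,\IC_p)\xrightarrow{\ \mathrm{HT}\ }H^0(C_{\IC_p},\Omega)(-1)\to0.
\]
For $\chi\in\cX$ put $\theta_\chi=\mathrm{HT}(\log\chi)$. An element $\sigma\in G_{K_v}$ acts on $\IC_p$-valued characters and cocycles by $\sigma\chi=\sigma\circ\chi\circ\sigma^{-1}$ and $\sigma\phi=\sigma\circ\phi\circ\sigma^{-1}$.

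Let $\widetilde C$ be the universal profinite \'etale cover of $C_{\IC_p}$. For each $c\in C(\IC_p)$ we choose a point $\tilde c\in\widetilde C$ above it and a basis of the cotangent space at $c$, rational over $K_v(c)$.

\begin{prop}\label{prop:eval}
Whenever $\theta_\chi(c)=0$ there is a linear form $b_c$ on the continuous cocycles $\pi\to\IC_p(\chi)$, vanishing on coboundaries, with the following properties.
\begin{enumerate}
\item Let $A$ be a reduced affinoid $\IC_p$-algebra, let $\chi:\mathrm{Sp}\,A\to\cX$ satisfy $\theta_\chi(c)=0$, and let $\phi:\pi\to A(\chi)$ be a cocycle. Then the function $s\mapsto b_c(\phi_s)$ belongs to $A$.
\item If $\theta_\chi\neq0$ has $r$ distinct zeros $c_1,\dots,c_r$, then the $b_{c_j}$ form a basis of $M_\chi^\vee$.
\item If $\chi\in X$ is non-trivial, then $b_c$ is the Hodge--Tate surjection $M_\chi\to H^0(L_\chi\otimes\Omega)$ followed by evaluation at $c$.
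\item Let $c$ be rational over a finite extension $k/K_v$. Then for $\sigma\in G_k$,
\[
b_c(\sigma\phi)=\varepsilon(\sigma)^{-1}\cdot(\sigma\chi)(\kappa_c(\sigma))\cdot\sigma(b_c(\phi)),
\]
where the cocycle $\kappa_c:G_k\to H$ represents, up to a universal sign, the Kummer class of $c-o\in J(k)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the canonical Higgs field of \cite{RC,HeuerModuli}, which builds on \cite{FaltingsSimpson,Pan}. Every vector bundle $\cV$ over $\widehat\cO$ on the pro-\'etale site of $C_{\IC_p}$ carries a functorial linear map $\Theta:\cV\to\cV\otimes\Omega(-1)$. Up to a choice of sign it has the following description. Let $\mathrm{Sp}\,R$ be a toric chart with coordinate $T$. If $\cV$ has a basis over the Kummer tower of $T$ on which $x\in\IZ_p(1)$ acts by $\exp(xa)$, with $a$ a matrix over $R$, then $\Theta=a\,dT/T$ in this basis.

We apply this to the bundle $\cV$ attached to $\rho=\left(\begin{smallmatrix}\chi&\phi\\0&1\end{smallmatrix}\right)$, and compute $\Theta$ near $c$ for a family as in (1). Choose a neighbourhood $U$ of $c$ isomorphic to the unit circle, so that $R=\IC_p\langle T^{\pm1}\rangle$. Finite \'etale covers split near $c$, so we may take $U$ so small that $\chi$ is as close to $1$ on $\pi_U=\pi_1(U)$ as we wish. Let $\tau:\pi_U\to\IZ_p$ be the Kummer character of $T$, with $\gamma$ the generator of its image. Let $R_\infty\subset\overline R$ be the completed rings of the Kummer tower and of the universal cover of $U$. A subscript $A$ denotes completed tensor product with $A$.

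We use two standard facts \cite[\S\S4--5]{Scholze}. First, by almost purity, $\ker\tau$ has invariants $R_\infty$ in $\overline R$, and its cocycles are coboundaries with a bounded loss of norm. Second, $R_\infty$ is the completed direct sum of the $R\,T^i$ for $i\in\IZ[1/p]\cap[0,1)$, and on the summands with $i\neq0$ the operator $\gamma-1$ has an inverse of norm at most $|p|^{-1}$. Both facts persist with coefficients in $A$, which is isomorphic as a Banach space to a completed direct sum of copies of $\IC_p$. The bounds do not depend on $U$.

Hence $\log\chi=\vartheta\tau+\partial\xi$ on $\pi_U$, with $\vartheta\in R_A$ and $\xi\in\overline R_A$ as small as we wish. Here $\vartheta\,dT/T=\theta_\chi$, because $\mathrm{HT}$ sends $\tau$ to $dT/T$. The operator $e^\vartheta\gamma-1$ is still invertible on the summands with $i\neq0$, and $(e^\vartheta-1)/\vartheta$ is a unit. A second application of the two facts therefore gives a change of basis $q=\left(\begin{smallmatrix}q_1&q_2\\0&1\end{smallmatrix}\right)\in\mathrm{GL}_2(\overline R_A)$ which turns $\rho|_{\pi_U}$ into $\exp\left(\tau\left(\begin{smallmatrix}\vartheta&\beta\\0&0\end{smallmatrix}\right)\right)$ for some $\beta\in R_A$. At each point of $\mathrm{Sp}\,A$ we obtain
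\begin{equation}\label{eq:higgs}
\Theta=q\begin{pmatrix}\vartheta&\beta\\0&0\end{pmatrix}q^{-1}\,\frac{dT}{T}.
\end{equation}

The bundle $\cV$ is trivialized on $\widetilde C$. We define $b_c(\phi)$ to be the upper right entry of $\Theta(\tilde c)$. Since $\vartheta(c)=0$, this entry is $q_1(\tilde c)\beta(c)\,dT/T$. It is linear in $\phi$, vanishes on coboundaries and satisfies (1). If $\chi$ has finite order, it is trivial on $\pi_U$, so $q_1=1$ and $\beta\,dT/T=\mathrm{HT}(\phi)$. This gives (3).

Moving $\tilde c$ by a deck transformation $\delta$ conjugates $\Theta(\tilde c)$ by $\rho(\delta)^{\pm1}$, and so multiplies $b_c$ by $\chi(\delta)^{\pm1}$. The deck transformations relating $\sigma\tilde c$ and $\tilde c$ project to the Kummer cocycle in $H$. Thus (4) follows from the canonicity of $\Theta$.

For (2), suppose that all $b_{c_j}(\phi)$ vanish. Near $c_j$ the function $\vartheta$ has a simple zero and $\beta(c_j)=0$. By \eqref{eq:higgs}, $\Theta/\theta_\chi$ extends across the $c_j$ to an endomorphism of $\cV$, which is a projector onto the first line. Now $H^0(\widetilde C,\widehat\cO)=\IC_p$ by the primitive comparison theorem, see \cite{Scholze,HeuerLine}. The projector is therefore a constant matrix commuting with $\rho$, and $\phi$ is a coboundary. As $\dim M_\chi=r$, this proves (2).
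\end{proof}

\section{Local criterion}\label{sec:criterion}

In this section we determine the monodromy of $M$ over $F$, and the twists which are projectively isomorphic to $M$. Fix a twist $M^\sharp$. The Hodge--Tate sequence has a unique Galois-equivariant splitting $\theta\mapsto u_\theta\in\Hom(H,\IC_p)$. If $\theta$ is defined over $k/K_v$, then $\sigma u_\theta=\varepsilon(\sigma)^{-1}u_\theta$ for $\sigma\in G_k$. Let $H_0\subset H$ be the intersection of the kernels of all the $u_\theta$. The map $\theta\mapsto\theta^\sharp=\mathrm{HT}(u_\theta\circ\alpha)$ is a linear isomorphism onto the differentials of $C'$.

We call a non-zero differential $\theta$ over $\overline{\IQ}_p$ \emph{admissible} if $\ker u_\theta=H_0$ and if $\theta$ and $\theta^\sharp$ have simple zeros, say $c_1,\dots,c_r$ and $c'_1,\dots,c'_r$. Applying $D_{\mathrm{dR}}/\mathrm{Fil}^0$ to $\alpha$ gives an isomorphism $d\alpha:\Lie J'\to\Lie J$ over $K_v$. Using the $p$-adic logarithms of the Jacobians, we put
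\[
\ell_j=\log_J(c_j-o),\qquad \ell_j^\sharp=d\alpha\bigl(\log_{J'}(c'_j-o')\bigr).
\]
For $\chi_0\in X$ and small $\lambda\in\IC_p$ let $\chi_\lambda=\chi_0\exp(\lambda u_\theta)$, so that $\theta_{\chi_\lambda}=\lambda\theta$. If $\lambda\neq0$, Proposition \ref{prop:eval}(2) provides bases of $M_{\chi_\lambda}$ and $M^\sharp_{\chi_\lambda}$ dual to the forms $b_{c_j}$ and $b_{c'_j}$. We give their $j$-th vectors the degrees $\ell_j$ and $\ell^\sharp_j$. All tensor constructions on these two spaces are then graded by the group $\Lie J\otimes\overline{\IQ}_p$. We show the following.

\begin{prop}\label{prop:graded}
Let $V$ be a finite direct sum of tensor products of $M$, $M^\sharp$ and their duals, and let $W\subset V\otimes_\Lambda F$ be a $G_K$-stable subspace. For almost all $\chi_0\in X$, the space $W$ extends to a subbundle near $\chi_0$, and for every admissible $\theta$ and all sufficiently small $\lambda\neq0$ the fibre $W_{\chi_\lambda}$ is a graded subspace of $V_{\chi_\lambda}$.
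\end{prop}

We first draw the consequences. Call a vector $m\in\IQ_p^r$, indexed by the zeros of $\theta$, \emph{trivial} if it is constant or, for hyperelliptic $C$, if it is invariant under $\iota$.

\begin{lemma}\label{lem:generic}
Let $\mathcal M\subset\IQ_p^r$ be finite. There are infinitely many admissible $\theta$, with pairwise disjoint sets of zeros, such that $\sum m_j\ell_j\neq0$ for all non-trivial $m\in\mathcal M$, and likewise for the $\ell^\sharp_j$.
\end{lemma}

\begin{proof}
It suffices to see that each condition holds on a dense open subset of $H^0(C_{\IC_p},\Omega)$. This is clear for having simple zeros that avoid a given finite set.

The condition $\ker u_\theta=H_0$ is open, because the primitive vectors of $H/H_0$ form a compact set. The values on $H$ of the $u_\omega$, for $\omega$ in a basis, generate a finitely generated extension of $\IQ_p$. The condition holds when the coordinates of $\theta$ are linearly independent over this field, and such $\theta$ are dense.

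Finally let $\omega,\omega'$ be regular differentials. The derivative of $\langle\omega,\sum m_j\ell_j\rangle$ as $\theta$ moves in the direction $\omega'$ is
\[
-\sum_jm_j\Res_{c_j}(\omega\omega'/\theta).
\]
If $C$ is not hyperelliptic, the forms $\omega\omega'/\theta$ span $H^0(\Omega(\sum c_j))$ by Max Noether's theorem, so their residues span the vectors with sum zero. If $C$ is hyperelliptic, the basis $x^i\,dx/y$ shows that the residues span the $\iota$-anti-invariant vectors. For non-trivial $m$ the locally analytic function $\sum m_j\ell_j$ thus has a nowhere vanishing derivative, and its zero set is nowhere dense. The same argument applies on $C'$.
\end{proof}

\begin{theorem}\label{thm:generic}
The image of $\Gamma$ is Zariski dense in $\mathbf P(M\otimes_\Lambda F)$.
\end{theorem}

\begin{proof}
Write $M_F=M\otimes_\Lambda F$. After enlarging $K$, the Zariski closure $\mathbf G$ of $\Gamma$ in $\mathrm{GL}(M_F)$ is connected. For non-trivial $\chi_0\in X$ the group $\Gamma$ acts semisimply on $M_{\chi_0}$, by Faltings' theorem \cite{FW} and because $\Gamma$ is normal in $G_K$. The radical of the $F$-algebra spanned by $\Gamma$ specializes, at almost all $\chi_0$, to a nilpotent ideal of the same dimension in the algebra spanned by $\Gamma$ on $M_{\chi_0}$. It is therefore zero, and $M_F$ is semisimple.

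We next show that $\cA=\End_\Gamma(M_F)$ equals $F$. For this we use a Galois homothety, as in \cite{EK}. By Bogomolov's theorem \cite{Bogomolov}, applied to a specialization of $J\times J'$ over a number field, some $\sigma_0\in G_K$ acts on $H\oplus H'$ as a scalar $z\neq\pm1$. Let $M^\sharp$ be the twist given by the curve $C$, with $\alpha=z$ and $\eta=1$. Composition of cocycles with $\sigma_0$ is a linear isomorphism $M\to M^\sharp$. The commutators of $\sigma_0$ with $G_K$ lie in $\Gamma$, so the induced injection $\cA\to\End(M^\sharp_F)$ is $G_K$-equivariant. We apply Proposition \ref{prop:graded} to its graph. It shows that $\cA_{\chi_\lambda}$ is graded, and that each of its degrees has both the form $\ell_i-\ell_j$ and the form $z(\ell_k-\ell_l)$.

Let $e_1,\dots,e_r$ be the standard basis of $\IQ_p^r$. Modulo trivial vectors, the $e_i-e_j$ with $i\neq j$ form a root system of type $A_{r-1}$ or $C_{r/2}$. As $z\neq\pm1$, the vector $e_i-e_j-z(e_k-e_l)$ is non-trivial whenever $i\neq j$. For the differentials $\theta$ supplied by Lemma \ref{lem:generic}, the algebra $\cA_{\chi_\lambda}$ therefore consists of diagonal matrices.

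Let $a\in\cA$. For almost all $\chi_0$ it is regular at $\chi_0$, and the forms $b_c$ are all non-zero on $M_{\chi_0}$, by Lemma \ref{lem:embed} and Proposition \ref{prop:eval}(3). Let $\lambda$ tend to $0$. We find that the $b_{c_j}$ are eigenvectors of the transpose of $a(\chi_0)$, and that their eigenvalues are all the roots of its characteristic polynomial. As $\theta$ varies we obtain infinitely many points $c$ for which $b_c$ is an eigenvector, and infinitely many of these share one eigenvalue. Their span is $H^0(L_{\chi_0}\otimes\Omega)^\vee$, which contains every $b_c$. Hence $a(\chi_0)$ has a single eigenvalue. It follows that $a-\tr(a)/r$ is nilpotent for every $a\in\cA$. Since $\cA$ is semisimple, $\cA=F$.

Thus $\mathfrak g=\Lie\mathbf G^{\mathrm{der}}$ is semisimple and acts absolutely irreducibly, and the same holds for its fibres near almost all $\chi_0$. It is $G_K$-stable. By Proposition \ref{prop:graded} and Lemma \ref{lem:generic}, applied to the vectors $e_i-e_j-e_k+e_l$, some such fibre $\mathfrak g_{\chi_\lambda}$ is normalized by the algebra $\mathfrak t$ of diagonal matrices orthogonal to the trivial vectors. The normalizer of an irreducible semisimple Lie algebra is its sum with the scalars. As $\mathfrak t$ has trace zero, it lies in $\mathfrak g_{\chi_\lambda}$.

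If $C$ is not hyperelliptic, $\mathfrak g$ is now a semisimple subalgebra of $\mathfrak{sl}_r$ of rank $r-1$, so it is $\mathfrak{sl}_r$. If $C$ is hyperelliptic, it is a semisimple subalgebra of $\mathfrak{sp}_r$ of rank $r/2$. Such a subalgebra is a block diagonal sum of symplectic algebras, and irreducibility gives $\mathfrak g=\mathfrak{sp}_r$.
\end{proof}

\begin{theorem}\label{thm:gentorelli}
Let $(C',\alpha,\eta)$ be a twist such that $t_\sigma(\chi)=t'_\sigma(\chi^\sharp)$ for all $\sigma\in\Gamma$ and $\chi\in X$. Then there are an isomorphism $f:C\to C'$ and a sign such that $f^*\chi^\sharp=\chi^{\pm1}$ for all $\chi\in X$. In particular $\eta=1$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:generic}, the Zariski closure of $\Gamma$ in $\mathbf P(M_F)\times\mathbf P(M_F^\sharp)$ surjects onto both simple factors. The identity of traces shows that it is not the whole product, so it is the graph of an isomorphism. Over $\overline F$ this isomorphism is induced by a linear map from $M_F$ to $M^\sharp_F$ or to its dual. In the second case we replace $(\alpha,\eta)$ by $(-\alpha,\eta^{-1})$. We obtain an isomorphism $\psi$ from $M_F$ to $M^\sharp_F$ over $\overline F$ which commutes with $\Gamma$ up to scalars. The line spanned by $\psi$ is unique, so it is defined over $F$ and $G_K$-stable.

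Take $\theta$ as in Lemma \ref{lem:generic}, with the $\ell_j$ distinct and the $\ell_j^\sharp$ distinct. By Proposition \ref{prop:graded}, for almost all $\chi_0$ the isomorphism $\psi(\chi_\lambda)$ is homogeneous of some degree $\delta$. Its matrix is then monomial, and after renumbering $\ell^\sharp_j=\ell_j+\delta$. Summing over $j$ determines $\delta$, so the matching of $c_j$ with $c'_j$ depends on $\theta$ but not on $\chi_0$. The forms $b_{c'_j}\circ\psi$ and $b_{c_j}$ are proportional at $\chi_\lambda$, and by continuity at $\chi_0$.

By Proposition \ref{prop:eval}(3) this says that $\Phi_{\chi_0}(c_j)=\Phi_{\chi_0^\sharp}(c'_j)$, where $\psi(\chi_0)$ is used to view both morphisms as maps to $\IP(M_{\chi_0}^\vee)$. As $\theta$ varies we get infinitely many such pairs of points. Their Zariski closure contains an irreducible curve $D\subset C\times C'$, on which the two morphisms agree for almost all $\chi_0$. By Lemma \ref{lem:embed}, finitely many of these characters give closed embeddings of both $C$ and $C'$ in one product of projective spaces. The two images meet in a curve, so they coincide, and $D$ is the graph of an isomorphism $f$. It is defined over $\overline K$, since the scheme of isomorphisms is finite.

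Pulling back $\cO(1)$ gives $f^*(L_{\chi_0^\sharp}\otimes\Omega)\cong L_{\chi_0}\otimes\Omega$. Thus $f^*\chi_0^\sharp=\chi_0$ for almost all $\chi_0$, and hence for all of them.
\end{proof}

It remains to prove Proposition \ref{prop:graded}. The idea is that Galois equivariance forces certain functions of $\lambda$ to be exponentials, and that an exponential can be continued to the boundary of $\cX$ only if it comes from an element of $H$. Put $u=u_\theta$ and let $Y$ be the identity component of the rigid group
\[
\{(\chi,\lambda)\in\cX\times\mathbb A^1:\log\chi=\lambda u\}.
\]
It is a smooth curve, \'etale over $\mathbb A^1$. Near the identity it is parametrized by $\lambda\mapsto\exp(\lambda u)$.

\begin{lemma}\label{lem:flow}
Let $\theta$ be defined over a finite extension $k/K_v$, and let $\kappa:G_k\to H$ be a cocycle. Suppose that a non-zero meromorphic function $w$ on $Y$ satisfies, near the identity,
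\[
w(\lambda')=d(\sigma)\exp\bigl(\lambda'u(\kappa(\sigma))\bigr)\,\sigma(w(\lambda)),\qquad\lambda'=\varepsilon(\sigma)^{-1}\sigma(\lambda),
\]
for all $\sigma\in G_k$ and some constants $d(\sigma)$. Then $\kappa$ is cohomologous to a cocycle with values in $\ker u$.
\end{lemma}

\begin{proof}
Expand the logarithmic derivative of $w$ as $m/\lambda+\sum_{n\geq0}a_n\lambda^n$, with $m\in\IZ$. The functional equation gives
\begin{equation}\label{eq:coeff}
a_0=u(\kappa(\sigma))+\varepsilon(\sigma)\sigma(a_0),\qquad a_n=\varepsilon(\sigma)^{n+1}\sigma(a_n)\quad(n\geq1).
\end{equation}
Non-trivial Tate twists of $\IC_p$ have no invariants \cite{Tate}, so $a_n=0$ for $n\geq1$. After scaling, $w_0=\lambda^{-m}w$ equals $\exp(a_0\lambda)$ near the identity, and $dw_0=a_0w_0\,d\lambda$ on all of $Y$. It follows that $w_0$ has no zeros or poles. For fixed $y'$ the function $w_0(yy')/w_0(y)$ has differential zero, so $w_0$ is a character of $Y$.

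By Pontryagin duality there is $h\in H$ such that $w_0(\chi)=\chi(h)$ on the torsion subgroup $Y\cap X$. The quotient $w_0/\chi(h)$ is then invariant under translation by $Y\cap X$. Let $\Delta\subset\mathbb A^1$ be any closed disc about $0$. For large $n$, the equation $\chi^{p^n}=\exp(p^n\lambda u)$ defines a finite \'etale $X[p^n]$-torsor over $\Delta$. Its component through the identity lies in $Y$ and is a Galois cover of $\Delta$ with group contained in $Y\cap X$. So $w_0/\chi(h)$ descends to $\Delta$, and its Taylor series $\exp((a_0-u(h))\lambda)$ converges there. As $\Delta$ is arbitrary, $a_0=u(h)$.

Finally $\varepsilon(\sigma)\sigma(u(h))=u(\sigma h)$, so \eqref{eq:coeff} becomes $u(\kappa(\sigma)+\sigma h-h)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:graded}]
By Theorem \ref{thm:MM}, for almost all $\chi_0$ the characters $\chi_0$ and $\chi_0^\sharp$ are non-trivial and $W$ extends to a subbundle near $\chi_0$. Choose a finite extension $k/K_v$ over which $\theta$ and all the $c_j$ and $c'_j$ are defined, and such that $G_k$ fixes $\chi_0$.

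Choose $\Lambda$-valued cocycles which give bases of $M$ and $M^\sharp$ near $\chi_0$. By Proposition \ref{prop:eval}(1), their values under the $b_{c_j}$ and $b_{c'_j}$ are analytic on the whole curve $\chi_0Y$, and by part (2) the two resulting matrices are generically invertible. The Pl\"ucker coordinates of $W$ in our homogeneous bases are therefore meromorphic on $Y$. A subspace is graded when its Pl\"ucker vector is homogeneous, since it is then stable under the torus defining the grading. So it suffices to show that two Pl\"ucker coordinates which are not identically zero have the same degree.

Let $w$ be their ratio, and let $\ell=\sum m_j\ell_j+\sum m'_j\ell_j^\sharp$ be the difference of their degrees, with $m_j,m'_j\in\IZ$ read off from the two basis vectors. An element $\sigma\in G_k$ carries $\chi_\lambda$ to $\chi_{\lambda'}$ and $W_{\chi_\lambda}$ to $W_{\chi_{\lambda'}}$. By Proposition \ref{prop:eval}(4), $w$ satisfies the hypothesis of Lemma \ref{lem:flow} with
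\[
\kappa=\sum m_j\kappa_{c_j}+\sum m'_j\,\alpha\circ\kappa_{c'_j}.
\]
As $\theta$ is admissible, the class of $\kappa$ comes from $H^1(k,H_0)$.

On the other hand, the Kummer map is the composite of $\log_J$ with the Bloch--Kato exponential $\Lie J\otimes k\to H^1(k,H\otimes\IQ_p)$. This exponential is injective and functorial, and its values are de Rham extensions \cite[\S3]{BK}. The class of $\kappa$ is therefore $\exp(\pm\ell)$. The corresponding extension of $\IQ_p$ by $H_0\otimes\IQ_p$ is a subrepresentation of a de Rham representation, hence Hodge--Tate. All its weights are zero by the definition of $H_0$. By Sen's theorem \cite{Sen} it becomes unramified over a finite extension $k'$ of $k$. Frobenius has no eigenvalue $1$ on $H_0$, since $J(k')$ has finite torsion, so the extension splits over $k'$. Hence $\exp(\ell)=0$ and $\ell=0$.
\end{proof}

\section{Specialization}\label{sec:special}

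We now pass from the generic point to individual covers. The group $G_K$ acts on $X$ through $H$.

\begin{lemma}\label{lem:dense}
For almost all $\chi\in X$, the image of $\Gamma$ is Zariski dense in $\mathbf P(M_\chi)$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:generic}, $\Gamma$ acts absolutely irreducibly on $\Lie\mathbf P(M_F)$. This is an open condition by Burnside's theorem, so it holds at almost all $\chi$. The Zariski closure of $\Gamma$ in $\mathbf P(M_\chi)$ is then either everything or finite. The action on $M_\chi$ factors through the automorphisms of the pro-$p$ completion of $\pi$ that are trivial on $H$, and these form a pro-$p$ group. A finite image would thus be a non-trivial $p$-group. By Schur's lemma its centre would act on $\Lie\mathbf P(M_\chi)$ by scalars. But the only scalar automorphism of a simple Lie algebra is the identity, a contradiction.
\end{proof}

\begin{prop}\label{prop:pairs}
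There are $G_K$-stable thin sets $Z\subset X$ and $Z'\subset X'$ with the following property. If $\chi\notin Z$ and $\chi'\notin Z'$ satisfy $t_\sigma(\chi)=t'_\sigma(\chi')$ for all $\sigma\in\Gamma$, then $f^*\chi'=\chi^{\pm1}$ for some isomorphism $f:C\to C'$.
\end{prop}

\begin{proof}
The pairs $(\chi,\chi')$ with equal traces are the zeros of an ideal of $\cO[[H\oplus H']]$. By Theorem \ref{thm:MM} they form a finite union of torsion cosets. This union is $G_K$-stable because $\Gamma$ is normal, so $G_K$ permutes its finitely many maximal cosets. Let $Z$ and $Z'$ be the unions of those projections of maximal cosets which are proper subsets of $X$ and $X'$.

It remains to treat a maximal coset $\Sigma$ that surjects onto both factors. Let $S$ be the group of which it is a translate. If $(1,\xi)\in S$, then $t'_\sigma(\chi')=t'_\sigma(\xi\chi')$ for all $\chi'\in X'$. Theorem \ref{thm:gentorelli}, applied to two copies of $C'$ with $\alpha=1$ and $\eta=\xi$, gives $\xi=1$. The same argument applies to the other factor. So $\Sigma$ is the graph of a map $\chi\mapsto\eta\cdot(\chi\circ\alpha)$ with $\alpha$ an isomorphism. An open subgroup of $G_K$ preserves $\Sigma$. After enlarging $K$ and $\cO$, the triple $(C',\alpha,\eta)$ is therefore a twist, and Theorem \ref{thm:gentorelli} provides $f$.
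\end{proof}

We enlarge $Z$ by adding the characters of order at most two, the exceptions to Lemma \ref{lem:dense}, and the characters $\chi$ such that $f^*\chi$ is a power of $\chi$ for some automorphism $f$ of $C$ not acting as $\pm1$ on $H$. The last set is thin. Indeed, suppose $f^N=1$ and $f^*\chi=\chi^a$, with $\chi$ of order $p^n$. Then $a^N\equiv1\pmod{p^n}$, so $p^e(a-z)\equiv0\pmod{p^n}$ for some $z\in\IZ_p$ with $z^N=1$, where $e$ depends only on $N$. Hence $\chi$ is trivial on $p^e(f_*-z)H$. This group is non-zero: $f_*$ is defined over $\IZ$, so it can only be a scalar if it is $\pm1$.

We then replace $Z$ by the union of its images under the maps $\chi\mapsto\chi^a$ for $a\in\IZ_p^\times$. It remains thin and $G_K$-stable. We enlarge $Z'$ in the same way.

Suppose that $\End(J)\otimes\IQ_p$ is a division algebra. By Faltings' theorems \cite{FW}, every open subgroup of $G_K$ then acts irreducibly on $H\otimes\IQ_p$. The maximal torsion cosets in the Zariski closure of $Z$ are proper and finite in number, so each is stable under an open subgroup. They must be points, and $Z$ is finite, as claimed in the introduction.

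\begin{proof}[Proof of Theorem \ref{thm:torelli}]
Isomorphic covers have isomorphic Prym varieties, so (2) implies (1). Conversely, a non-zero homomorphism between $P_\chi$ and $P_{\chi'}$ is defined over a finite extension of $K$. By \eqref{eq:decomp} and Lemma \ref{lem:dense}, it gives an isomorphism $M_{\chi^a}\cong M'_{\chi'^b}$ of representations of an open subgroup of $\Gamma$, for some $a$ and $b$ prime to $p$. The Zariski closure of $\Gamma$ in $\mathbf P(M_{\chi^a})\times\mathbf P(M'_{\chi'^b})$ is then a proper subgroup, hence the graph of an isomorphism. Such an isomorphism is induced by a linear map or a duality, so $t_\sigma(\chi^a)=t'_\sigma(\chi'^b)$ for all $\sigma\in\Gamma$. Proposition \ref{prop:pairs} gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hodge}]
Take $C'=C$ and replace $Z$ by $Z\cup Z'$. Let $\mathbf S_\chi$ be the semisimple group named in (1) or (2). We first check that it contains the Hodge group of $P_\chi$. Each embedding of $\IQ(\chi)$ occurs $g-1$ times in $H^{1,0}(P_\chi)$. So the Weil classes $\bigwedge^r_{\IQ(\chi)}H^1(P_\chi,\IQ)$ are Hodge classes, and the Hodge group lies in the special unitary group of the polarization. If $C$ is hyperelliptic, $\iota$ lifts to $C_\chi$ and generates with the deck group a dihedral group (see \cite{LO}). Its group algebra acts on $P_\chi$ through the $2\times2$ matrices over $\IQ(\chi)^+$. Thus $P_\chi$ is isogenous to $B^2$, where $B$ has real multiplication by $\IQ(\chi)^+$, and the Hodge group again lies in $\mathbf S_\chi$. In both cases $\dim\mathbf S_\chi=[\IQ(\chi)^+:\IQ]\dim\mathbf P(M_\chi)$.

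Let $\chi_1,\dots,\chi_s\notin Z$ generate groups that are pairwise inequivalent under $\mathrm{Aut}(C)$, and put $P=\prod P_{\chi_i}$. Consider the characters $\chi_i^a$, with $a$ running over the units modulo the order of $\chi_i$, up to sign. By Proposition \ref{prop:pairs} and our enlargement of $Z$, no two of them give the same function $\sigma\mapsto t_\sigma$. So $\Gamma$ is dense in the product of any two of the simple groups $\mathbf P(M_{\chi_i^a})$. By the Goursat--Ribet lemma it is dense in the product of all of them.

Let $G_p$ be the connected $p$-adic monodromy group of $P$. We have shown that its derived group has dimension at least $\sum\dim\mathbf S_{\chi_i}$. By Deligne's theorem \cite{Deligne},
\[
G_p\subset\mathrm{MT}(P)_{\IQ_p}\subset\Bigl(\mathbb G_m\cdot\prod\mathbf S_{\chi_i}\Bigr)_{\IQ_p}.
\]
The similitude character is non-trivial on $G_p$, so both inclusions are equalities. This determines the Hodge groups. Taking commutants gives the endomorphism algebras in (1) and (2); in (1) we use that the standard representation of $\mathrm{SL}_r$ is not self-dual.

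We have also proved the Mumford--Tate conjecture for $P$ at $p$. Over a number field this implies it at every prime \cite[Theorem 4.3]{LP}. The general case follows by specializing to a number field with the same $p$-adic Galois image \cite[\S10.6]{Serre}.

By the first fundamental theorem of invariant theory, the invariants of $\prod\mathbf S_{\chi_i}$ in the cohomology of a power of $P$ are generated by pairings and, in case (1), by determinants. The pairings are spanned by divisor classes. By polarization, the determinants are spanned by pullbacks of Weil classes under homomorphisms to the $P_{\chi_i}$. The Weil classes of the Prym variety of a cyclic \'etale cover are algebraic by Schoen's theorem \cite{Schoen}, see also \cite{PZ}. This proves the Hodge conjecture for all powers of $P$, and hence for their factors. Together with the Mumford--Tate conjecture it implies the Tate conjecture.
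\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tower}]
The Jacobian of $C_n$ has dimension $(g-1)p^{2gn}+1$. It is isogenous to the product of $J$ and of one $P_\chi$ for each non-trivial cyclic subgroup of $X[p^n]$. Call the product of $J$ and the $P_\chi$ with $\chi\in Z$ its exceptional part, and do the same for $C'_n$. Both exceptional parts have dimension $O(p^{(2g-1)n})$. By Theorem \ref{thm:torelli}, a given simple abelian variety occurs outside the exceptional part in at most one of the two Jacobians. The dimension of a common factor is therefore at most the sum of the dimensions of the exceptional parts.
\end{proof}

\begin{remark}\label{rem:examples}
Infinite exceptional sets do occur. If $C$ is not hyperelliptic and covers a curve of smaller genus at least two, then infinitely many characters pulled back from that curve have non-simple Prym varieties. The exceptional cosets need not come from abelian subvarieties of $J$ either. Let $f$ be an automorphism of $C$ of order three, let $p\equiv1\pmod3$, and let $z\in\IZ_p$ be a primitive cube root of unity. The characters with $f^*\chi=\chi^z$ form an infinite torsion coset. For each non-trivial one, $f$ lifts to $C_\chi$ and induces an automorphism of $P_\chi$ which acts on $\IQ(\chi)^+$ with order three. So $P_\chi$ has more endomorphisms than Theorem \ref{thm:hodge} allows.
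\end{remark}

\end{document}
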